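\documentclass[12pt]{amsart}

\newcommand{\bbZ}{\mathbb{Z}}
\newcommand{\bbF}{\mathbb{F}}
\newcommand{\calD}{\mathcal{D}}
\newcommand{\calE}{\mathcal{E}}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Alt}{Alt}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\PSL}{PSL}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\HH}{H}
\theoremstyle{plain}
\newtheorem{lemma}{Lemma}
\newtheorem{thm}[lemma]{Theorem}
\newtheorem{cor}[lemma]{Corollary}

\begin{document}

\title{Wiegold's problem for alternating covers of curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\maketitle

\section*{Introduction}

Throughout, $\Sigma$ is a closed oriented surface of genus $g\geq 2$
and $\pi$ is its fundamental group.

An unramified cover of $\Sigma$ of degree $n$ with alternating
monodromy is given by a surjection $\rho:\pi\to\Alt(n)$, taken up to
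conjugation in $\Sym(n)$. As the complex structure on $\Sigma$ varies,
these covers form a moduli space which is finite over $M_g$. Its
components correspond to the orbits of the mapping class group on the
classes of surjections. The {\em Schur invariant}
$\rho_*[\Sigma]\in\HH_2(\Alt(n),\bbZ)$ is constant on each orbit. For
$n\geq 8$ it lies in a group of order two.

Wiegold's conjecture says that, for $k\geq 3$, the automorphism group
of the free group $F_k$ is transitive on the normal subgroups with a
given finite simple quotient. The corresponding problem for surfaces
(see \cite{Lubotzky} and \cite{DT}) asks whether the surjections of
$\pi$ onto a finite simple group are classified by their Schur
invariant. For alternating groups this would say that the moduli space
above has exactly two components. It would be an unramified counterpart
of the theorems of Clebsch, Hurwitz and Gabai--Kazez (see \cite{GK}) on
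simply branched covers.

We show that for alternating groups the answer is negative in {\em
every} genus $g\geq 2$. For infinitely many $n$ we construct a {\em
characteristic} subgroup of $\pi$ with quotient $\Alt(n)$. Every curve
of genus $g$ thus has a distinguished unramified cover with monodromy
$\Alt(n)$, and these covers form an additional component, of degree one
over $M_g$. The classification of finite simple groups is not used.
Wiegold's conjecture for free groups is not decided here.

When the finite group is fixed and the genus is large, the Schur
invariant does classify surjections, by work of Livingston
\cite{Livingston} and Dunfield--Thurston \cite{DT}. In fixed genus,
Funar and Lochak \cite{FL} obtained characteristic simple quotients of
$\pi$ from quantum representations; these are groups of Lie type. For
the free group $F_2$, characteristic simple quotients of Lie type were
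found by Chen, Lubotzky and Tiep \cite{CLT}, and alternating ones by
Hanany \cite{Hanany}. As far as we know, the alternating case was open
for closed surfaces of every genus $g\geq 2$.

As in those papers, we look for an almost simple quotient of the
automorphism group in which the inner automorphisms survive. Ours comes
from the action on $\PSL_2(\bbF_p)$-covers of $\Sigma$ branched at one
point. Actions of this kind were shown to be alternating or symmetric
by Gilman \cite{Gilman} for free groups, by Dunfield and Thurston
\cite{DT} for closed surfaces whose genus is large in terms of the
finite group, and by Meiri and Puder \cite{MP} for the punctured torus.
Here the genus must stay fixed while $p$ grows. From \cite{MP} we take
the use of a power of a Dehn twist which acts only where the twisting
curve has unipotent monodromy.

Section~1 contains the group theory. Its main output is a supply of
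mapping classes of one handle which move very few covers. In section~2
we pinch curves on $\Sigma$ to obtain simple formulas for other mapping
classes, and use them to separate one particular cover from all the
others. In section~3 we deduce that the action is primitive and
contains a 3-cycle, so that Jordan's theorem applies.

\section{Permutations with small support}

The support of a permutation is the set of points that it moves. Let
$\sigma$ and $\tau$ be permutations of a finite set and put
$I=\supp\sigma\cap\supp\tau$. One checks that $\sigma\tau y=\tau\sigma
y$ for every $y$ outside $I\cup\sigma^{-1}I\cup\tau^{-1}I$. Hence
\begin{equation}\label{comm}
 |\supp(\tau^{-1}\sigma^{-1}\tau\sigma)|\leq 3\,|\supp\sigma\cap\supp\tau|.
\end{equation}
The first lemma is a variant of Bochert's argument on the minimal
degree of doubly transitive groups (see \cite[\S5.4]{DM}).

\begin{lemma}\label{bochert}
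  Let $Q$ be a group of permutations of a finite set $X$, and let $x\in
  X$. Suppose that there is a random element $\sigma$ of $Q$ which
  always moves $x$, and which moves each $y\neq x$ with probability at
  most $1/6$. Then $Q$ contains a 3-cycle.
\end{lemma}
\begin{proof}
  Among the elements of $Q$ that move $x$, let $\tau$ have support of
  the least size $s$. With probability at least $5/6$ the point $\tau
  x$ is fixed by $\sigma$. Conditioned on this, the expected number of
  points of $\supp\tau\setminus\{x,\tau x\}$ moved by $\sigma$ is at
  most $(s-2)/5$. So we can choose $\sigma$ moving $x$ and fixing $\tau
  x$, with
  \[ |\supp\sigma\cap\supp\tau|\leq 1+(s-2)/5. \]
  Since $\sigma\tau x=\tau x\neq\tau\sigma x$, the commutator
  $\tau^{-1}\sigma^{-1}\tau\sigma$ moves $x$. By \eqref{comm} and
  minimality we get $s\leq 3+3(s-2)/5$, so $s\leq 4$. The two supports
  therefore meet only in $x$. The commutator is then a non-trivial even
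  permutation moving at most three points.
\end{proof}

From now on we fix a prime
\[ p\equiv 7 \pmod{40},\qquad p>30000, \]
and put $G=\PSL_2(\bbF_p)$. Call an element of $G$ {\em unipotent} if
its order is $p$, and {\em generic} if its order is prime to $p$ and
greater than $100$. Traces are computed on lifts to $\SL_2(\bbF_p)$.
The eigenvalues of a lift of an element of order $m$ are $2m$-th roots
of unity. So the traces of non-generic elements lie in a set of at most
$2+\sum_{m=2}^{100}(m-1)<5000$ values.

\begin{lemma}\label{psl} The group $G$ has the following properties.
\begin{enumerate}
\item A proper subgroup $K$ of $G$ has order prime to $p$ or lies in a
  Borel subgroup. Every element of $[K,K]$ is a square in $G$.
\item Let $h\neq 1$, let $\beta$ be unipotent and let $k$ be uniformly
  distributed in $G$. Then $k^{-1}hk\beta$ is unipotent with
  probability at most $6/p$, and generic with probability at least
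  $1/2$.
\item If $A$ is unipotent and $A,B$ generate $G$, then $BA^j$ is
  generic for at least half of the residues $j$ modulo $p$.
\item If $A$ is generic and $B$ is arbitrary, then $BA^j$ is unipotent
  for at most two residues $j$ modulo the order of $A$.
\end{enumerate}
\end{lemma}
\begin{proof}
  By Dickson's theorem (see \cite[II.8.27]{Huppert}) a proper subgroup
  lies in a Borel subgroup, or lies in a dihedral group of order $p\pm
  1$, or is one of $\Alt(4)$, $\Sym(4)$, $\Alt(5)$. In the dihedral
  case the commutator subgroup consists of squares. In the other cases
  its elements have odd order or order two. All involutions of $G$ are
  conjugate, and they are squares because $G$ has a cyclic subgroup of
  order $(p+1)/2$, which is divisible by $4$. This proves (1).

  For (2) we may take
  $\beta=\left(\begin{smallmatrix}1&r\\0&1\end{smallmatrix}\right)$
  with $r\neq 0$, and $k$ uniform in $\SL_2(\bbF_p)$. If $v$ is the
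  first column of $k$, then
  \[ \tr(k^{-1}hk\beta)=\tr h+r\det(v,hv). \]
  The quadratic form $\det(v,hv)$ is non-zero since $h$ is not a
  scalar, so it takes each value at most $2p$ times. Each trace thus
  occurs with probability at most $2p/(p^2-1)<3/p$, and (2) follows.

  In (3) the elements $A$ and $B$ have no common fixed line. Taking a
  unipotent lift of $A$, we see that $\tr(BA^j)$ is a non-constant
  affine function of $j$. It takes every value once, and (3) follows.

  In (4) write $\tr(BA^j)=r\xi^j+s\xi^{-j}$, where $\xi$ is an
  eigenvalue of $A$. If this trace is $\pm2$, then $\xi^{2j}$ is a root
  of the non-zero polynomial $r^2Z^2+(2rs-4)Z+s^2$. The value of
  $\xi^{2j}$ determines $j$ modulo the order of $A$.
\end{proof}

Let $M$ be the group of permutations of $G\times G$ generated by
\[ \lambda(A,B)=(A,BA),\qquad \mu(A,B)=(AB,B). \]
It contains $\omega=\lambda\mu^{-1}\lambda$, which is given by
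$\omega(A,B)=(B^{-1},BAB^{-1})$. The subgroup generated by a pair is
constant on $M$-orbits. If $L\subset G$ has order $p$, then $M$ acts on
$L\times L\cong\bbF_p^2$ through a surjection $M\to\SL_2(\bbF_p)$,
which does not depend on $L$.

\begin{lemma}\label{handle}
  Let $P\subset M$ be the subgroup fixing every pair that does not
  generate a group of order $p$. Then $P$ maps onto $\SL_2(\bbF_p)$.
\end{lemma}
\begin{proof}
  Call a normal subgroup of $M$ {\em large} if its image in
  $\PSL_2(\bbF_p)$ is non-trivial. A large subgroup maps onto the
  perfect group $\SL_2(\bbF_p)$. So the commutator of two large
  subgroups is large, and hence so is their intersection. By
  Lemma~\ref{psl}(1) it is enough to find, for each of the three kinds
  of pairs below, a large subgroup fixing all pairs of that kind.

  Put $\sigma=\lambda^{(p^2-1)/2}$. It moves $(A,B)$ exactly when $A$
  is unipotent, and its image in $\PSL_2(\bbF_p)$ has order $p$.

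  {\em Pairs generating a group of order prime to $p$.} The kernel of
  the action on these pairs contains $\sigma$, so it is large.

  {\em Pairs in a Borel subgroup $D$ with non-trivial image in $D/L$,}
  where $L\subset D$ has order $p$. The group $D/L$ is cyclic of order
  $(p-1)/2$ and acts faithfully on $L$. The kernel $K$ of the action of
  $M$ on $(D/L)^2$ is independent of $D$ and contains $\sigma$, so it
  is large. A non-trivial pair in $D/L$ is a character $\chi\neq 1$ of
  the free group of rank two. The pairs lying over it form the
  two-dimensional space of cocycles with values in $L$ twisted by
  $\chi$. The group $K$ acts linearly on this space and fixes the line
  of coboundaries. Hence the second derived subgroup of $K$, which is
  large, acts trivially.

  {\em Pairs generating $G$.} Give an $M$-orbit of such pairs the
  uniform measure, and let $\delta$ be the probability that $A$ is
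  unipotent. Apply Lemma~\ref{psl}(3) and (4) on each orbit of
  $\lambda$, and use $\omega$ to exchange the two entries. This gives
  \begin{align*}
   \delta/2&\leq\Pr(A\text{ unipotent},\ B\text{ generic})\\
           &=\Pr(A\text{ generic},\ B\text{ unipotent})\leq 2/100.
  \end{align*}
  So a uniformly random conjugate $\sigma'$ of $\sigma$ in $M$ moves a
  given generating pair with probability at most $1/25$.

  Choose $\tau\in M$, non-trivial in $\PSL_2(\bbF_p)$, so that the set
  $S$ of generating pairs moved by $\tau$ is as small as possible.
  Suppose that $S$ is not empty. The probability that $\sigma'$ moves
  at least a third of $S$ is at most $3/25$. In $\PSL_2(\bbF_p)$ the
  centraliser of the image of $\sigma'$ is a uniformly random subgroup
  of order $p$, so it contains the image of $\tau$ with probability at
  most $1/(p+1)$. Choose $\sigma'$ avoiding both events. Its commutator
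  with $\tau$ is non-trivial in $\PSL_2(\bbF_p)$, and by \eqref{comm}
  it moves fewer than $|S|$ generating pairs. This is a contradiction.
  Thus $S$ is empty, and the kernel of the action on generating pairs
  is large.
\end{proof}

\section{Degenerate surfaces}

Mark a point of $\Sigma$. Let $\Gamma^{\pm}$ be the group of isotopy
classes of homeomorphisms of the marked surface, and $\Gamma$ the
subgroup preserving the orientation. By the theorem of
Dehn--Nielsen--Baer we have $\Gamma^{\pm}=\Aut(\pi)$. By the Birman
exact sequence, the group $N\cong\pi$ of inner automorphisms consists
of the classes which become trivial when the marked point is forgotten
(see \cite[Chapters 4 and 8]{FM}).

The fundamental group $F$ of the complement of the marked point is free
on standard generators $a_1,b_1,\dots,a_g,b_g$. The loop around the
puncture is $c=\prod_{i=1}^g[a_i,b_i]$, where $[r,s]=rsr^{-1}s^{-1}$.
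We abbreviate
\[ u=a_{g-1},\qquad w=b_{g-1},\qquad a=a_g,\qquad b=b_g. \]
Let $H\subset\Sigma$ be the one-holed torus that carries $a$ and $b$,
and let $F'\subset F$ be generated by the other $2g-2$ generators. Then
$c=c'[a,b]$ with $c'\in[F',F']$.

Let $\Omega$ be the set of homomorphisms $F\to G$ which send $c$ to a
non-square, taken modulo $\Aut(G)$. The group $\Gamma^{\pm}$ acts on
this finite set. We write its points as $(f,A,B)$, where $f$ is the
restriction to $F'$ and $A$, $B$ are the images of $a$, $b$. If $A$ and
$B$ commute, then $f(c')$ is a non-square, and Lemma~\ref{psl}(1) gives
the following.
\begin{quote}
  If $A$ and $B$ commute, then $f$ is surjective. In particular, for
  fixed $f$, distinct commuting pairs give distinct points of $\Omega$.
\end{quote}

We use four kinds of elements of $\Gamma$.
\begin{enumerate}
\item[I] The twists about $a$ and $b$ leave $f$ unchanged, and generate
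  the action of the group $M$ on $(A,B)$.
\item[II] Call a class {\em exterior} if it is supported outside $H$.
  It leaves the pair $(A,B)$ unchanged up to conjugation. Pinching the
  boundary of $H$ gives a torus attached at a node to a punctured
  surface $\Sigma'$ of genus $g-1$, with fundamental group $F'$. An
  orientation-preserving homeomorphism of $\Sigma'$ fixing the node
  lifts, after an isotopy, to an exterior class. If it induces
  $\phi\in\Aut(F')$, then this class acts by
  \[ (f,A,B)\mapsto(f\phi,A,B)\qquad\text{whenever }AB=BA. \]
  Dragging the node around loops gives all inner automorphisms of
  $F'$. So for each $r\in F'$ there is an exterior class, a {\em push},
  which at every point with $AB=BA$ keeps $f$ and conjugates $(A,B)$ by
  $f(r)$.
\item[III] Pinching $a$ gives $\Sigma'$ with two points identified, and
  $b$ becomes a path joining them. Dragging the two points around loops
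  gives, for all $r,s\in F'$, a class which acts on the points with
  $A=1$ by
  \[ (f,1,B)\mapsto(f,1,f(r)Bf(s)^{-1}). \]
  We call it a {\em slide}.
\item[IV] The simple curve $e=w^{-1}a$ bounds a pair of pants together
  with $w$ and $a$. The twist $t$ about $e$ is the automorphism
  \[ u\mapsto ue^{-1},\quad w\mapsto ewe^{-1},\quad
     a\mapsto eae^{-1},\quad b\mapsto be^{-1}, \]
  the other generators being fixed. Put $E=f(w)^{-1}A$. Then $t^j$
  replaces $(A,B)$ by a conjugate of $(A,E^{-j}B)$, and it fixes the
  point $(f,A,B)$ if $E^j=1$.
\end{enumerate}
The group $\Gamma$ is generated by the twists about the $2g+1$
Humphries curves (see \cite[\S4.4]{FM}). These can be taken to be $a$,
$b$, $e$ and non-separating curves disjoint from $H$.

Define $f_0:F'\to G$ by
\[ f_0(u)=\begin{pmatrix}1&1\\0&1\end{pmatrix},\qquad
   f_0(w)=\begin{pmatrix}0&-1\\1&0\end{pmatrix}, \]
and $f_0(a_i)=f_0(b_i)=1$ for $i\leq g-2$. The element $f_0(w)$ has
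order two, and $f_0(c')$ has trace $3$. If $f_0(c')$ were the square of
an element of trace $s$, then $s^2-2=\pm3$. But neither $5$ nor $-1$ is
a square modulo $p$. So $x_0=(f_0,1,1)$ is a point of $\Omega$. We put
\[ X=\Gamma x_0. \]
Slides show that $X$ contains $(f_0,1,B)$ for every $B\in G$.

Let $U\subset X$ be the set of points at which $A$ and $B$ generate a
group of order $p$. It is stable under $M$ and under exterior classes.
By its definition, the group $P$ of Lemma~\ref{handle} fixes every
point of $X$ outside $U$.

\begin{lemma}\label{separate}
  Let $x=(f_0,1,\beta)$ with $\beta$ unipotent, and let $\Gamma_x$ be
  its stabiliser. For every $y\in X$ other than $x$, at most one sixth
  of the orbit $\Gamma_xy$ lies in $U$.
\end{lemma}
\begin{proof}
  Let $X_1$ be the set of all points $(f_0,1,\beta')$ with $\beta'$
  unipotent. Let $\calE$ be the set of pairs $(x',y')$ in the
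  $\Gamma$-orbit of $(x,y)$ such that $x'\in X_1$. The fibre of
  $\calE\to X_1$ over $x$ is $\Gamma_xy$. Any point of $X_1$ can be
  carried to any other by a push followed by an element of $M$, and
  these preserve $U$. So the proportion of pairs with $y'\in U$ is the
  same in every fibre, and it suffices to bound this proportion in
  $\calE$. Write $y'=(f,A,B)$. Divide the pairs with $y'\in U$ into the
  set $\calE_0$ where $A=1$ and the set $\calE_1$ where $A\neq1$.

  {\em The set $\calE_0$.} Fix $x'=(f_0,1,\beta')$. The slides with
  $f_0(r)\beta'f_0(s)^{-1}=\beta'$ fix $x'$, so they permute the points
  $y'=(f,1,B)$ of the fibre over $x'$. Consider the orbit of one such
  point under these slides.

  If $\ker f\neq\ker f_0$, then $f(\ker f_0)$ is a non-trivial normal
  subgroup of $G$, and hence equals $G$. The last entry then runs
  through all of $G$, and a proportion $2/p$ of its values are
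  unipotent. If the kernels are equal, we may take $f=f_0$. Then
  $B\neq\beta'$, because $y'\neq x'$. The last entry runs through the
  elements $k^{-1}(B\beta'^{-1})k\beta'$ with $k\in G$. By
  Lemma~\ref{psl}(2) a proportion at most $6/p$ of these are unipotent.
  Therefore
  \[ |\calE_0|\leq\frac6p\,|\calE|. \]

  {\em The set $\calE_1$.} Let $d\in F'$ be represented by a
  non-separating simple curve on $\Sigma'$, and suppose that
  $f_0(d)^2=1$. We claim that
  \begin{equation}\label{oned}
    |\{(x',y')\in\calE_1 : f(d)\neq1\}|\leq\frac{4}{100}\,|\calE|.
  \end{equation}
  All non-separating simple curves on $\Sigma'$ are equivalent under
  homeomorphisms. After applying an exterior class to $\calE$ we may
  thus assume that $d=w$. This replaces $f_0$ by some $f_0\phi$, and we
  use only that the square of its value on $w$ is trivial.

  The class $t^2$ fixes each $x'$, so it permutes $\calE$. Suppose that
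  $(x',y')\in\calE_1$ and that $E=f(w)^{-1}A$ is generic. Since
  $B\in\langle A\rangle$, the point $t^{2j}y'$ lies in $U$ only if
  $E^{2j}\in\langle A\rangle$, that is, only if $E^{2j}=1$. So at most
  a proportion $2/100$ of the orbit of $(x',y')$ under $t^2$ lies in
  $\calE_1$. Summing over such orbits, at most $\frac2{100}|\calE|$
  pairs of $\calE_1$ have generic $E$.

  Pushes give an action of $F'$ on the set in \eqref{oned}. They keep
  $f$ and conjugate $A$ by $f(r)$, and $f$ is surjective. By
  Lemma~\ref{psl}(2), with $h=f(w)^{-1}$, the element $E$ is generic on
  at least half of each orbit. This proves \eqref{oned}.

  We now average over $d$, by the device of random subproducts (see
  \cite{BCFLS}). Let $\calD$ consist of the words
  \[ d=d_1\cdots d_{g-2}\,w^{-1},\qquad d_i\in\{1,a_i,b_i^{-1}\}; \]
  for $g=2$ it consists of $w^{-1}$ alone. The formula for $\omega$
  shows that a class supported in the $i$-th handle takes $a_i$ to
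  $b_i^{-1}$. So each $d$ is the image under a homeomorphism of a word
  $a_{i_1}\cdots a_{i_m}$ with $i_1<\dots<i_m$. Such a word is a simple
  curve in the planar surface obtained by cutting along the $a_i$, and
  it is non-zero in homology. Also $f_0(d)^2=1$. Thus \eqref{oned}
  holds for each $d\in\calD$.

  Any surjection $f:F'\to G$ is non-trivial on at least a third of
  $\calD$. Indeed, suppose that $f$ is non-trivial on the $i$-th handle
  for some $i\leq g-2$. Whatever the other letters are, one of the
  three choices of $d_i$ gives $f(d)\neq1$. If there is no such $i$,
  then $f(u)$ and $f(w)$ generate $G$, so $f(d)=f(w)^{-1}\neq1$ for all
  $d$. Averaging \eqref{oned} gives
  $|\calE_1|\leq\frac{12}{100}|\calE|$. The lemma follows because
  $6/p+12/100<1/6$.
\end{proof}

\section{The main theorem}

Three facts about the action on $X$ remain to be proved.

\begin{lemma}\label{cycle}
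  Some element of $\Gamma$ acts on $X$ as a 3-cycle.
\end{lemma}
\begin{proof}
  Let $x=(f_0,1,\beta)$ with $\beta$ unipotent. By Lemma~\ref{handle}
  some $\sigma_0\in P$ moves $x$, and its support lies in $U$. Let
  $\gamma$ be uniformly distributed in the image of $\Gamma_x$ in
  $\Sym(X)$, and put $\sigma=\gamma^{-1}\sigma_0\gamma$. Then $\sigma$
  always moves $x$. It moves $y\neq x$ only if $\gamma y\in U$, which
  has probability at most $1/6$ by Lemma~\ref{separate}. So
  Lemma~\ref{bochert} applies.
\end{proof}

\begin{lemma}\label{primitive}
  The action of $\Gamma$ on $X$ is primitive.
\end{lemma}
\begin{proof}
  Let $\sim$ be an invariant equivalence relation other than equality,
  and let $x=(f_0,1,\beta)$ with $\beta$ unipotent. By transitivity
  there is a point $y\neq x$ with $y\sim x$. By Lemma~\ref{separate} we
  may move $y$ by $\Gamma_x$ so that it lies outside $U$. Then $P$
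  fixes $y$, so the orbit $Px$ lies in one class. Lemma~\ref{handle}
  now gives
  \[ (f_0,1,\beta)\sim(f_0,1,\beta^2). \]
  The relation induced on the points $(f_0,1,B)$ is, by slides,
  invariant under left and right translation of $B$. Its classes are
  therefore the cosets of a normal subgroup of $G$, which contains
  $\beta$. Hence all the points $(f_0,1,B)$ are equivalent.

  Let $f=f_0\phi$, where $\phi$ comes from an exterior class, and let
  $C_f$ be the class of $(f,1,1)$. Applying that exterior class shows
  that $C_f$ contains every $(f,1,B)$. Since $M$ fixes $(f,1,1)$, it
  preserves $C_f$. Applying $\omega$ shows that $C_f$ also contains
  every $(f,A,1)$.

  The twist $t$ fixes $(f,f(w),1)$, so it preserves $C_f$. On the other
  hand, $t$ takes $(f,1,1)$ to $(f\tau,1,f(w))$, where $\tau$ is the
  twist $u\mapsto uw$ about $w$. Therefore $C_{f\tau}=C_f$. In other
  words, the twist about $w$ preserves each of the classes $C_f$.
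  Exterior classes permute the $C_f$, so the same is true of the twist
  about any non-separating curve disjoint from $H$.

  We have shown that all the Humphries generators preserve $C_{f_0}$.
  Hence $C_{f_0}=X$.
\end{proof}

\begin{lemma}\label{inner}
  The set $X$ is stable under $\Gamma^{\pm}$, and $N$ acts on it
  non-trivially.
\end{lemma}
\begin{proof}
  The homomorphism $x_0$ factors through the fundamental group of the
  punctured torus obtained by collapsing all handles except the one
  carrying $u$ and $w$. This torus has a reflection inducing $u\mapsto
  u$, $w\mapsto w^{-1}$ up to conjugation. If we place the collapsed
  handles on a fixed circle, the reflection lifts to an
  orientation-reversing homeomorphism of the marked surface. It fixes
  $x_0$ because $f_0(w)$ has order two. So $\Gamma^{\pm}x_0=X$.

  Put $a'=c'a$, so that $c=a'\cdot ba^{-1}b^{-1}$. The simple curves
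  $a$ and $a'$ bound an annulus containing the marked point. The twists
  about them therefore differ by an element of $N$. The twist about $a$
  fixes $x_0$. The twist about $a'$ takes $b$ to $b\,a'^{\,-1}$, on
  which $x_0$ has the value $f_0(c')^{-1}\neq1$. Since $x_0(b)=1$, this
  twist moves $x_0$.
\end{proof}

\begin{thm}\label{main}
  Let $g\geq2$, and let $p>30000$ be a prime congruent to $7$ modulo
  $40$. There are an integer $n$ with $p^2<n<p^{6g}$ and a homomorphism
  $\Aut(\pi)\to\Sym(n)$ which maps the inner automorphisms onto
  $\Alt(n)$. In particular, for infinitely many $n$ the group $\pi$ has
  a characteristic subgroup with quotient $\Alt(n)$.
\end{thm}
\begin{proof}
  Put $n=|X|$. The points $(f_0,1,B)$ are distinct, so $|G|\leq
  n\leq|G|^{2g}$, which gives the stated bounds. By Lemma~\ref{inner}
  we have a homomorphism $\theta$ from $\Aut(\pi)=\Gamma^{\pm}$ to
  $\Sym(X)$.

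  Jordan's theorem says that a finite primitive group containing a
  3-cycle contains the alternating group (see \cite[Theorem
  3.3A]{DM}). By Lemmas~\ref{cycle} and \ref{primitive} the image of
  $\theta$ is thus $\Alt(X)$ or $\Sym(X)$. Its normal subgroup
  $\theta(N)$ is non-trivial by Lemma~\ref{inner}, so it contains
  $\Alt(X)$.

  The sign of $\theta$, restricted to $N\cong\pi$, is a class in
  $\HH^1(\Sigma,\bbF_2)$ fixed by all mapping classes. Such a class is
  zero, so $\theta(N)=\Alt(X)$. Finally, $N\cap\ker\theta$ is normal in
  $\Aut(\pi)$, and this means that it is characteristic in $\pi$. By
  Dirichlet's theorem there are infinitely many choices of $p$.
\end{proof}

\begin{cor}
  Let $g\geq2$ and let $n$ be as in Theorem~\ref{main}.
  \begin{enumerate}
  \item The Schur invariant does not classify the surjections
    $\pi\to\Alt(n)$, even up to automorphisms of both groups. The
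    moduli space of unramified covers of degree $n$ of curves of genus
    $g$ with monodromy $\Alt(n)$ has at least three components, one of
    which has degree one over $M_g$.
  \item Every group which contains $\pi$ as a normal subgroup maps onto
    $\Alt(n)$ or $\Sym(n)$.
  \end{enumerate}
  Moreover, there is an absolute constant $\kappa>0$ such that, for
  infinitely many $n$, the classification of surjections onto $\Alt(n)$
  by the Schur invariant fails in some genus $g\geq\kappa\log n$.
\end{cor}
\begin{proof}
  Let $\rho:\pi\to\Alt(n)$ be a surjection with characteristic kernel.
  Since $\Aut(\Alt(n))=\Sym(n)$, the class of $\rho$ is fixed by the
  mapping class group. It therefore gives a component of degree one.
  The kernel of $\rho$ contains no non-separating simple curve, for
  otherwise it would contain all of them, and they generate $\pi$.

  Put $s=(12)(34)$. By a theorem of Piccard \cite{Piccard}, every
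  non-trivial element of $\Alt(n)$ belongs to a generating pair; let
  $s,h$ be such a pair. For $s'=1$ or $s'=(13)(24)$, define a
  surjection $\pi\to\Alt(n)$ by
  \[ a_1\mapsto s,\qquad b_1\mapsto s',\qquad b_2\mapsto h, \]
  sending the other generators to $1$. Its Schur invariant is the
  commutator of lifts of $s$ and $s'$ to the double cover of $\Alt(n)$.
  This is trivial in the first case. It is non-trivial in the second,
  where the lifts generate a quaternion group. Both surjections kill
  $a_2$, so neither is equivalent to $\rho$, and one of them has the
  same invariant as $\rho$. This proves (1).

  For (2), compose the conjugation action on $\pi$ with the
  homomorphism of Theorem~\ref{main}.

  For the last assertion, fix $p$ and let $g$ vary. We have
  $g>(\log n)/(6\log p)$. By (1) and the classification in large genus
  \cite{Livingston,DT}, a given $n$ arises for only finitely many $g$.
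  So infinitely many $n$ occur.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BCFLS} L.~Babai, G.~Cooperman, L.~Finkelstein, E.~Luks and
\'A.~Seress, \emph{Fast Monte Carlo algorithms for permutation groups},
J. Comput. System Sci. \textbf{50} (1995).

\bibitem{CLT} W.~Y.~Chen, A.~Lubotzky and P.~H.~Tiep, \emph{Finite
simple characteristic quotients of the free group of rank 2}, arXiv
preprint (2023).

\bibitem{DM} J.~D.~Dixon and B.~Mortimer, \emph{Permutation groups},
Graduate Texts in Mathematics 163, Springer, 1996.

\bibitem{DT} N.~M.~Dunfield and W.~P.~Thurston, \emph{Finite covers of
random 3-manifolds}, Invent. Math. \textbf{166} (2006).

\bibitem{FM} B.~Farb and D.~Margalit, \emph{A primer on mapping class
groups}, Princeton University Press, 2012.

\bibitem{FL} L.~Funar and P.~Lochak, \emph{Profinite completions of
Burnside-type quotients of surface groups}, Comm. Math. Phys.
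\textbf{360} (2018).

\bibitem{GK} D.~Gabai and W.~H.~Kazez, \emph{The classification of maps
of surfaces}, Invent. Math. \textbf{90} (1987).

\bibitem{Gilman} R.~Gilman, \emph{Finite quotients of the automorphism
group of a free group}, Canad. J. Math. \textbf{29} (1977).

\bibitem{Hanany} L.~Hanany, arXiv preprint on alternating and other
simple characteristic quotients of the free group of rank two.

\bibitem{Huppert} B.~Huppert, \emph{Endliche Gruppen I}, Springer,
1967.

\bibitem{Livingston} C.~Livingston, \emph{Stabilizing surface
symmetries}, Michigan Math. J. \textbf{32} (1985).

\bibitem{Lubotzky} A.~Lubotzky, \emph{Dynamics of $\mathrm{Aut}(F_n)$
actions on group presentations and representations}, in Geometry,
rigidity, and group actions, University of Chicago Press, 2011.

\bibitem{MP} C.~Meiri and D.~Puder, \emph{The Markoff group of
transformations in prime and composite moduli}, with an appendix by
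D.~Carmon, Duke Math. J. \textbf{167} (2018).

\bibitem{Piccard} S.~Piccard, \emph{Sur les bases du groupe
sym\'etrique et du groupe alternant}, Math. Ann. \textbf{116} (1939).

\end{thebibliography}

\end{document}
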